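\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

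\title{A derived Torelli theorem for O'Grady tenfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Fourier--Mukai partners of projective hyperk\"ahler manifolds of OG10 type.
Every partner is again of OG10 type, and two such manifolds are partners exactly when their integral extended Mukai lattices are Hodge isometric.
There is no condition on the Picard number.
We also determine which isometries are induced by equivalences, allowing Brauer twists.
As an application, Fourier--Mukai partnership is stable under specialization in smooth projective families of O'Grady tenfolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $Y_1$ and $Y_2$ be proper and flat over a Noetherian base $S$, and let $K$ be a bounded coherent kernel on $Y_1\times_S Y_2$.
Guisado Villalgordo and Lank prove that the locus $\operatorname{FM}(K)\subseteq S$ over which $K$ gives an equivalence is open \cite[Theorem 1.2]{GL}.
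The fibers outside this locus may still be Fourier--Mukai partners through some other kernel.

\begin{question}\label{q:main}
If the general fibers of two smooth projective families are Fourier--Mukai partners, are all fibers partners?
\end{question}

Without further hypotheses the answer is no, since $\PP^1\times\PP^1$ degenerates to the second Hirzebruch surface.
For K3 surfaces the answer is yes.
The reason is the derived Torelli theorem of Mukai and Orlov \cite{Orl}, which turns derived equivalence into a closed condition on periods.
This article proves such a theorem for O'Grady's ten-dimensional deformation type of hyperk\"ahler manifolds.

We work over $\C$ and write $D(X):=D^b_{\operatorname{coh}}(X)$.
Let $X$ be a hyperk\"ahler (i.e.\ irreducible holomorphic symplectic) manifold.
Its \textbf{extended Mukai lattice} is
\[
\Ht(X,\Z):=\Z\alpha\oplus H^2(X,\Z)\oplus\Z\beta .
\]
Here $H^2$ carries the Beauville--Bogomolov form, the classes $\alpha,\beta$ are isotropic, orthogonal to $H^2$ and of type $(1,1)$, and $(\alpha,\beta)=-1$.
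The \textbf{transcendental homology lattice} is
\[
T^\sharp(X):=\{t\in H^2(X,\Z)^\vee : t\perp\operatorname{NS}(X)\}\subseteq H^2(X,\Q).
\]
For OG10 type it contains the usual transcendental lattice with index $1$ or $3$.

\begin{theorem}\label{thm:torelli}
Let $X$ be a projective hyperk\"ahler manifold of OG10 type.
For a smooth projective variety $Y$, the following are equivalent:
\begin{enumerate}
\item $D(X)\simeq D(Y)$
\item $Y$ is of OG10 type, and $\Ht(X,\Z)$ is Hodge isometric to $\Ht(Y,\Z)$
\item $Y$ is of OG10 type, and $T^\sharp(X)$ is Hodge isometric to $T^\sharp(Y)$.
\end{enumerate}
\end{theorem}

This answers Question \ref{q:main} for O'Grady tenfolds.

\begin{corollary}\label{cor:families}
Let $S$ be an irreducible variety, and let $Y_1\to S$ and $Y_2\to S$ be smooth projective morphisms with connected fibers.
Assume that the fibers of $Y_1$ are of OG10 type.
Then the set of $s\in S(\C)$ with $D(Y_{1,s})\simeq D(Y_{2,s})$ is a countable union of Zariski closed subsets.
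It is all of $S(\C)$ if the geometric generic fibers are partners, or if $\operatorname{FM}(K)\neq\emptyset$ for some kernel $K$.
\end{corollary}

\subsection{Background and relation to earlier work}

Taelman showed that equivalences between hyperk\"ahler varieties act on the rational extended Mukai lattices \cite{Tae}.
He computed the image of the autoequivalence group, up to index two, for certain Hilbert squares.
For $K3^{[n]}$ type, Beckmann found an integral structure preserved by equivalences \cite{Bec}.
Sufficient conditions for derived equivalence in that type are given in \cite{KK,Zha}.

Markman deformed locally free kernels along twistor lines \cite{Mar24}, and Kapustka--Kapustka observed that they remain equivalences \cite{KK}.
Maulik--Shen--Yin--Zhang used these kernels to show that birational varieties of $K3^{[n]}$ type are derived equivalent \cite{MSYZ}.
See \cite{DWZ} for Kummer type.

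The closest earlier work is that of Hartlieb--Shah \cite{HS}.
They obtain hyperholomorphic kernels from two transverse Lagrangian fibrations, and prove that birational varieties of OG10 type are derived equivalent.
Section \ref{sec:bundles} uses the same construction, and their theorem on birational models is a special case of Theorem \ref{thm:torelli}.
The new points are that such kernels realize every oriented integral Hodge isometry, that no other isometries occur, and that there are no partners of another deformation type.

\subsection{The induced isometries}

We prove a more precise statement.
It allows twists, which are needed in the proof even for untwisted varieties.
The terminology is recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:isometries}
Let $\bX$ and $\bY$ be projective twisted hyperk\"ahler manifolds, with $X$ of OG10 type.
For a similitude $\phi\colon\Ht(X,\Q)\to\Ht(Y,\Q)$, the following are equivalent:
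\begin{enumerate}
\item $\phi$ is induced by a Fourier--Mukai equivalence $D(\bX)\to D(\bY)$
\item $Y$ is of OG10 type, and $\phi$ is a rational multiple of an orientation-preserving isometry $\Ht(X,\Z)\to\Ht(Y,\Z)$ that takes the period of $\bX$ to the period of $\bY$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:aut}
For a projective $X$ of OG10 type, the image of $\operatorname{Aut}D(X)$ in $O(\Ht(X,\Q))$ is the group of orientation-preserving Hodge isometries of $\Ht(X,\Z)$.
\end{corollary}

\subsection{Moduli spaces of sheaves}

Let $S$ be a projective K3 surface.
An \textbf{O'Grady tenfold of $S$} is the symplectic resolution of a moduli space of semistable sheaves on $S$, with respect to a generic polarization, whose Mukai vector is $2w$ with $w^2=2$.

\begin{corollary}\label{cor:moduli}
Let $X$ and $X'$ be O'Grady tenfolds of $S$ and $S'$.
Then $D(X)\simeq D(X')$ if and only if $D(S)\simeq D(S')$.
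In particular, $D(X)$ does not depend on $w$.
\end{corollary}

\subsection{Methodology and related approaches}

Fix a period in the extended Mukai lattice.
Each rational isotropic line orthogonal to it determines a twisted O'Grady tenfold, up to birational equivalence.
We construct locally free equivalences for pairs of lines that span a hyperbolic plane with no short negative vector.
An elementary lemma on binary forms shows that these pairs connect all lines and all birational models.

For the converse, we compose a given equivalence with one of these so that it fixes the line $\Q\beta$.
We then deform it to a generic twist on a nonprojective manifold, where it must come from an isomorphism.
This follows the strategy of Huybrechts--Macr\`i--Stellari for K3 surfaces \cite{HMS}.
It needs an analytic deformation theorem for twisted kernels, which we prove.
Infinitesimal versions are due to Toda \cite{Tod}, and the argument is a form of the semiregularity principle of Bloch and Buchweitz--Flenner \cite{BF}.

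The main inputs specific to OG10 are Onorati's computation of the monodromy group and Yu's Poincar\'e sheaf.
We do not treat other deformation types, and we do not claim that a given kernel extends over a special fiber.

\subsection{Organization}

Section \ref{sec:prelim} fixes notation.
Sections \ref{sec:deform} and \ref{sec:cusp} apply to arbitrary hyperk\"ahler manifolds.
Sections \ref{sec:lagrangian} and \ref{sec:bundles} construct kernels, and Section \ref{sec:connect} proves Theorem \ref{thm:isometries}.
The remaining statements are deduced in Section \ref{sec:ramifications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Extended Mukai lattices}

Let $X$ be hyperk\"ahler of dimension $2n$, with symplectic form $\sigma_X$.
We orient the positive four-spaces of $\Ht(X,\R)$ by $(\operatorname{Re}\sigma_X,\operatorname{Im}\sigma_X,\omega,\alpha-\beta)$, where $\omega$ is a K\"ahler class.
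The Looijenga--Lunts--Verbitsky algebra gives an action of $\mathfrak{so}(\Ht(X,\Q))$ on $H^*(X,\Q)$, compatible with parallel transport; see \cite[\S3]{Tae}.
Cup product with $\lambda\in H^2$ corresponds to
\[
e_\lambda(x)=(\lambda,x)\beta-(\beta,x)\lambda .
\]
We write $e^\lambda:=\exp(e_\lambda)$.

A \textbf{similitude} is a linear isomorphism that multiplies the form by a nonzero constant.
An isomorphism $F\colon H^*(X,\Q)\to H^*(Y,\Q)$ \textbf{induces} a similitude $\phi\colon\Ht(X,\Q)\to\Ht(Y,\Q)$ if $F\xi F^{-1}=\phi\xi\phi^{-1}$ for all $\xi\in\mathfrak{so}(\Ht(X,\Q))$.
This determines $\phi$ up to a scalar.
We use the same word for a kernel whose cohomological transform is $F$.

\begin{reminder}\label{rem:taelman}
Every equivalence $\Phi$ between projective hyperk\"ahler manifolds induces a similitude \cite[Theorems A, B and \S4]{Tae}.
The subalgebra of $H^*(X,\Q)$ generated by $H^2$ is the harmonic part of $\operatorname{Sym}^n\Ht(X,\Q)$, with $1$ corresponding to $\alpha^n/n!$.
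If $\Phi$ is an autoequivalence and $n$ is odd, then $\Phi$ acts on this subalgebra by $\operatorname{Sym}^n\phi$ for a unique Hodge isometry $\phi$, and it induces $\phi$ \cite[Theorem C and \S4]{Tae}.
This is the representation in Corollary \ref{cor:aut}.
\end{reminder}

For a quadratic space $V$, set
\[
\Omega(V):=\{\sigma\in\PP(V_\C):(\sigma,\sigma)=0,\ (\sigma,\bar\sigma)>0\}.
\]
Denote by $P_\sigma\subseteq V_\R$ the positive plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$.

\subsection{Twists and integral transforms}

A $\bar\partial$-closed $(0,2)$-form $\theta$ on a complex manifold defines an $\cO^*$-gerbe with a smooth trivialization.
A \textbf{$\theta$-twisted vector bundle} is a smooth bundle with an operator satisfying $\bar\partial_E^2=-2\pi i\theta$.
Twisted coherent sheaves and perfect complexes are those on the gerbe.
After tensoring with smooth functions a twisted perfect complex becomes untwisted, so it has a rational Chern character.
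The category and the Chern character depend only on the class of $\theta$ in $H^2(\cO)$.
On a compact K\"ahler manifold, if $B$ is a real class with $B^{0,2}=\theta$, then $e^{-B}\ch$ of a twisted vector bundle is a sum of $(p,p)$-classes.
This is the twisted Chern character of \cite{HSt}.

A \textbf{twisted hyperk\"ahler manifold} is a pair $\bX=(X,\theta)$ with $\theta\in H^2(X,\cO_X)$.
Its \textbf{period} is the line spanned by $\sigma_X+(\theta,\sigma_X)\beta=e^B\sigma_X$.
It is \textbf{projective} if $X$ is projective and $B$ can be chosen rational.
In that case $D(\bX)$ denotes the bounded derived category of twisted coherent sheaves.
For $\lambda\in H^2(X,\Z)$, tensoring with a smooth line bundle gives an equivalence
\begin{equation}\label{eq:shift}
D(X,\theta)\simeq D(X,\theta+\lambda^{0,2})\quad\text{inducing }e^\lambda .
\end{equation}

A kernel from $\bX$ to $\bY$ is a $(\theta_Y-\theta_X)$-twisted perfect complex $K$ on $X\times Y$.
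Its cohomological transform is defined by $\ch(K)\sqrt{\operatorname{td}}$, and in the projective case this respects composition \cite[\S1]{HSt}.
We write $K_x$ and $K_y$ for the derived restrictions to $\{x\}\times Y$ and $X\times\{y\}$.
If $\bX$ and $\bY$ are projective of dimension $2n$, then $K$ gives an equivalence exactly when
\begin{equation}\label{eq:BO}
\Hom(K_x,K_x)=\C,\qquad \Ext^i(K_x,K_{x'})=0\ \text{ unless } x=x' \text{ and } 0\le i\le 2n
\end{equation}
for all $x,x'\in X$ \cite[Theorem 3.2.1]{Cal00}.

\begin{lemma}\label{lem:hodge}
Let $X,Y$ be hyperk\"ahler, with real classes $B_X,B_Y$ of degree two.
Let $\kappa\in H^*(X\times Y,\Q)$ be such that the transform $F$ defined by $\kappa\sqrt{\operatorname{td}}$ induces $\phi$.
Then $e^{B_X-B_Y}\kappa$ is a sum of $(p,p)$-classes if and only if $\phi(e^{B_X}\sigma_X)\in\C e^{B_Y}\sigma_Y$.
\end{lemma}

\begin{proof}
The operator acting on $H^{p,q}(X)$ by $p-q$ lies in $\mathfrak{so}(\Ht(X,\C))$.
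It acts by $2$ on $\sigma_X$, by $-2$ on $\bar\sigma_X$, and by zero on their orthogonal complement.
The first condition says that $e^{-B_Y}Fe^{B_X}$ intertwines these operators for $X$ and $Y$.
This holds exactly when the real similitude $e^{-B_Y}\phi e^{B_X}$ intertwines them, which is the second condition.
\end{proof}

\subsection{Cusps and models}

Let $U$ denote the unimodular hyperbolic plane.
For OG10 type, $H^2(X,\Z)\cong U^3\oplus E_8(-1)^2\oplus A_2(-1)$ and $\int_X\lambda^{10}=945(\lambda,\lambda)^5$ \cite{Rap}.
Fix an oriented lattice $\Lambda$ isometric to $\Ht(X,\Z)$, and let $G$ be its group of orientation-preserving isometries.
Note that $-1\in G$.

A \textbf{cusp} is a rational isotropic line in $\Lambda_\Q$.
We often use the same letter for a cusp and for a generator.
The discriminant group of $\Lambda$ is $\Z/3$ and has no nonzero isotropic element.
Hence Eichler's criterion \cite[Proposition 3.3]{GHS} shows that $G$ is transitive on primitive isotropic vectors.
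Applying it again in the complement of a copy of $U$ gives two further facts:
\begin{itemize}
\item $G$ is transitive on bases of primitive isotropic sublattices of rank two
\item any two cusps are orthogonal to some sublattice isometric to $U$.
\end{itemize}

For $\sigma\in\Omega(\Lambda)$, put $N(\sigma):=\Lambda_\Q\cap\sigma^\perp$.
We call $\sigma$ \textbf{projective} if $N(\sigma)$ contains a positive definite plane.
Then $N(\sigma)$ is nondegenerate, with exactly two positive directions.

\begin{definition}
Let $v$ be a cusp orthogonal to $\sigma\in\Omega(\Lambda)$.
A \textbf{model} of $(v,\sigma)$ is a twisted manifold $\bX$ of OG10 type together with an orientation-preserving isometry $\iota\colon\Ht(X,\Z)\to\Lambda$ that takes $\Q\beta$ to $v$ and the period of $\bX$ to $\sigma$.
A kernel between models $(\bX,\iota)$ and $(\bX',\iota')$ with the same period is \textbf{compatible} if it induces $\iota'^{-1}\iota$.
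For projective models, we write $\bX\sim\bX'$ if a compatible equivalence exists.
\end{definition}

A model is projective exactly when $\sigma$ is.
Indeed, if $\sigma$ is projective, then $\iota^{-1}N(\sigma)$ contains an isotropic vector $e^B\alpha$ with $B$ rational.
So $\theta=B^{0,2}$ and $\operatorname{NS}(X)$ contains a positive class, and Huybrechts' projectivity criterion applies.
The converse is clear.

Let $\mathbb{H}(v,\sigma)$ be the hyperbolic space of positive lines in $(v+P_\sigma)^\perp/v$.
The K\"ahler cone of a model defines an open subset of it.
If $v$ and $w$ are non-orthogonal cusps, both orthogonal to $\sigma$, then the isomorphisms
\begin{equation}\label{eq:identify}
v^\perp/v\cong\langle v,w\rangle^\perp\cong w^\perp/w
\end{equation}
of rational quadratic spaces identify $\mathbb{H}(v,\sigma)$ with $\mathbb{H}(w,\sigma)$.

\begin{lemma}\label{lem:models}
There are a constant $M$ and sets $\Delta(v)$ of integral classes in $v^\perp/v$, depending $G$-equivariantly on $v$, with the following properties.
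\begin{enumerate}
\item Every $\delta\in\Delta(v)$ satisfies $-M\le\delta^2<0$.
\item The \textbf{walls} $\delta^\perp$, for $\delta\in\Delta(v)$ orthogonal to $\sigma$, are locally finite in $\mathbb{H}(v,\sigma)$. The resulting chambers are exactly the K\"ahler cones of the models of $(v,\sigma)$.
\item Two models with the same chamber differ by an isomorphism, the sign of $\iota$, and a change of twist as in \eqref{eq:shift}.
\end{enumerate}
\end{lemma}

\begin{proof}
We may write $\Lambda=\Z\alpha\oplus L\oplus\Z\beta$ with $v=\Q\beta$.
Up to sign, the isometry of a model is $e^\lambda\eta$, where $\lambda\in L$ and $\eta\colon H^2(X,\Z)\to L$ is an oriented marking.
By \eqref{eq:shift}, we may take $\lambda=0$.
The monodromy group is $O^+(L)$ \cite{Ono}, so the pairs $(X,\eta)$ form one connected component of the marked moduli space.
The twist is determined by $\sigma$.
Let $\Delta(v)$ consist of the primitive MBM classes.
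Then (1) is \cite[Corollary 1.4]{AV20}, and it implies local finiteness.
The rest is the global Torelli theorem together with the description of K\"ahler cones \cite[Theorems 2.2 and 5.16]{Mar11}, \cite[Theorems 1.17 and 1.19]{AV15}.
\end{proof}

\section{Deforming kernels}\label{sec:deform}

\begin{setup}\label{setup}
Let $\bX$ and $\bY$ be projective twisted hyperk\"ahler manifolds.
Let $K$ be the kernel of an equivalence $D(\bX)\to D(\bY)$ that induces a similitude $\phi$.
Then $X$ and $Y$ have the same dimension $2n$, and $\phi$ matches the periods by Lemma \ref{lem:hodge}.
Let $S$ be a small ball, centered at the period $0$ of $\bX$, in the manifold
\[
\{s\in\Omega(\Ht(X,\Q)) : s\perp\beta,\ s\perp\phi^{-1}\beta\}.
\]
Local Torelli gives families $\mathcal{X},\mathcal{Y}$ over $S$ and twisted fibers $\bX_s,\bY_s$ with periods $s$ and $\phi(s)$.
\end{setup}

Represent the twists by closed real two-forms, and let $B$ be their difference on $X\times Y$.
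These forms present the gerbes by locally constant cocycles.
Hence the Atiyah class $\operatorname{at}(K)$ is defined as in the untwisted case.

\begin{lemma}\label{lem:semiregular}
Consider Setup \ref{setup}.
The following map is injective:
\[
\tau\colon\Ext^2(K,K)\to\bigoplus_pH^{p+2}(X\times Y,\Omega^p),\qquad \xi\mapsto\operatorname{tr}(\xi\circ\exp\operatorname{at}(K)).
\]
\end{lemma}

\begin{proof}
The canonical bundle is trivial.
By Serre duality, the transpose of $\tau$ is, up to signs,
\[
\bigoplus_pH^{4n-2-p}(X\times Y,\textstyle\bigwedge^pT)\to\Ext^{4n-2}(K,K),\qquad\eta\mapsto\eta\lrcorner\exp\operatorname{at}(K).
\]
Restrict it to classes pulled back from $X$.
It is then the composite
\[
\bigoplus_pH^{4n-2-p}(X,\textstyle\bigwedge^pT_X)\to\Ext^{4n-2}(\cO_\Delta,\cO_\Delta)\to\Ext^{4n-2}(K,K).
\]
The first arrow is contraction with the exponential of the universal Atiyah class.
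This is the Hochschild--Kostant--Rosenberg isomorphism \cite[\S4]{Cal05}.
The twist does not affect it, since the difference of the two pullbacks of a locally constant cocycle is canonically trivial near the diagonal.
The second arrow is convolution with $K$, which is bijective because $K$ is invertible.
So the transpose of $\tau$ is surjective.
\end{proof}

\begin{proposition}\label{prop:deform}
Consider Setup \ref{setup}.
After shrinking $S$, the kernel $K$ extends to a twisted perfect complex on $\mathcal{X}\times_S\mathcal{Y}$.
Each fiber $K_s$ is a kernel from $\bX_s$ to $\bY_s$ that satisfies \eqref{eq:BO} and $\ch(K_s)=\ch(K)$.
\end{proposition}

\begin{proof}
By Kuranishi's construction, we may regard both families as complex structures on fixed smooth manifolds, with Beltrami differentials holomorphic in $s$.
We use these to identify the $(0,q)$-forms on all fibers.
Adding holomorphic multiples of $\bar\sigma_X$ and $\bar\sigma_Y$ to $B$ gives closed complex two-forms $B(s)$, with $B(0)=B$, whose $(0,2)$-parts $\theta(s)$ represent the twists on $X_s\times Y_s$.

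\emph{Step 1: the obstruction.}
Represent $K$ by a bounded complex $(E,d_E)$ of twisted vector bundles.
Choose a graded connection $\nabla$ on $E$ whose $(0,1)$-part is $\bar\partial_E$.
Let $\nabla''_s$ be its $(0,1)$-part on the fiber over $s$.
The space $A^{0,*}(\operatorname{End}E)$, with its total grading and the differential $\delta:=[\nabla''_0+d_E,-]$, is an elliptic complex computing $\Ext^*(K,K)$.
For $a$ of total degree one, put
\[
R(s,a):=(\nabla''_s+d_E+a)^2+2\pi i\,\theta(s).
\]
This has total degree two and is holomorphic in $(s,a)$.
It vanishes at $(0,0)$, where its derivative in $a$ is $\delta$.

Fix Hermitian metrics, and work in Sobolev spaces of high order.
The implicit function theorem gives a holomorphic $a(s)\in\operatorname{im}\delta^*$ with $a(0)=0$ and $\delta^*R(s,a(s))=0$.
It is smooth, because it solves the elliptic equation $\delta^*R(s,a)+\delta\delta^*a=0$.
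Write $D_s:=\nabla''_s+d_E+a(s)$ and $R(s):=R(s,a(s))$.
Let $o(s)\in\Ext^2(K,K)$ be the harmonic part of $R(s)$.

The Bianchi identity $[D_s,R(s)]=0$ gives $\|\delta R(s)\|_{k-1}\le C|s|\,\|R(s)\|_k$.
Since $\delta^*R(s)=0$, the elliptic estimate gives $\|R(s)-o(s)\|_k\le C'|s|\,\|R(s)\|_k$.
Therefore, in the uniform norm,
\begin{equation}\label{eq:estimate}
R(s)=o(s)+O(|s|\,|o(s)|).
\end{equation}

\emph{Step 2: the obstruction vanishes.}
Consider
\[
F(s):=(\nabla+d_E+a(s))^2+2\pi i\,B(s).
\]
By Chern--Weil theory for superconnections, $\operatorname{Str}\exp F(s)$ is closed.
It represents $e^{-B(s)}\ch(K)$, up to a nonzero constant in each degree.
Give a $(p,q)$-form with values in endomorphisms of degree $j$ the weight $q-p+j$.
Then $F(s)=R(s)+F_0(s)+F_{-2}(s)$, with terms of weights $2$, $0$ and $-2$.
The form $F_0(0)$ represents $\pm\operatorname{at}(K)$.

The class of $B(s)$ differs from a real class by an element of $H^{2,0}\oplus H^{1,1}$.
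So Lemma \ref{lem:hodge} shows that $e^{-B(s)}\ch(K)$ has no component of weight $2$.
By \eqref{eq:estimate}, the weight $2$ part of $\operatorname{Str}\exp F(s)$ is
\[
\operatorname{Str}\bigl(R(s)e^{F_0(s)}\bigr)+O(|R(s)|^2)=\operatorname{Str}\bigl(o(s)e^{F_0(0)}\bigr)+O(|s|\,|o(s)|).
\]
The fibers are K\"ahler.
Integrate against a smoothly varying basis of the harmonic forms of weight $-2$.
This gives $\tau(o(s))=O(|s|\,|o(s)|)$.
By Lemma \ref{lem:semiregular}, we get $o(s)=0$ for small $s$, and hence $R(s)=0$.

Since $D_s$ is holomorphic in $s$, the operator $D_s+\bar\partial_S$ on the total space has square $-2\pi i\theta$.
After locally writing $\theta$ as a $\bar\partial$-exact form, it becomes a flat antiholomorphic superconnection.
Such an object is locally isomorphic to the Dolbeault complex of a bounded complex of holomorphic bundles \cite[Lemma 4.5]{Blo}, \cite[Chapter 5]{BSW}.
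We obtain a twisted perfect complex extending $K$.
Its underlying smooth graded bundle is $E$, so $\ch(K_s)=\ch(K)$.

\emph{Step 3: invertibility.}
Let $Q$ be the convolution over $S$ of this complex with its dual, shifted by $2n$.
By Grauert's theorem, $Q$ is a twisted perfect complex on $\mathcal{X}\times_S\mathcal{X}$, and its formation commutes with restriction to fibers.
We have $Q_0\cong\cO_\Delta$.
After shrinking $S$, the complex $Q$ is therefore an $S$-flat sheaf that is locally generated by one element.
So it is a twisted line bundle on a flat deformation of the diagonal.
As $H^0(X,T_X)=0$, this deformation is the relative diagonal.
Up to shift, the derived fibers of $Q_s$ compute the Ext groups in \eqref{eq:BO}.
Hence \eqref{eq:BO} holds for $K_s$.
\end{proof}

\section{Equivalences that fix the cusp}\label{sec:cusp}

\begin{lemma}\label{lem:finite}
Let $Y$ be a very general deformation of a hyperk\"ahler manifold.
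For all but countably many $\theta\in H^2(Y,\cO_Y)$, every $\theta$-twisted coherent sheaf has finite support.
\end{lemma}

\begin{proof}
Every subvariety of $Y$ is trianalytic \cite{Ver95}.
So $\sigma_Y$ is nonzero on each irreducible subvariety $Z$ of dimension $d>0$.
Fix a K\"ahler class $\omega$ and write $\theta=t\bar\sigma_Y$.
Suppose that such a $Z$ lies in the support of a $\theta$-twisted sheaf.
Pull the sheaf back along a resolution $\nu\colon Z'\to Z\subseteq Y$.
The pullback has rank $r>0$.
Its determinant gives a class $\ell\in H^2(Z',\Z)$ with $\ell^{0,2}=r\nu^*\theta$.
Hence
\[
\int_Y\nu_*\ell\cdot\sigma_Y\,\omega^{d-2}=rt\int_Y[Z]\cdot\bar\sigma_Y\sigma_Y\,\omega^{d-2}.
\]
The integral on the right is nonzero.
There are only countably many possibilities for $r$ and for the integral classes $\nu_*\ell$ and $[Z]$, and hence for $t$.
\end{proof}

\begin{proposition}\label{prop:cusp}
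Consider Setup \ref{setup}, and assume that $\phi(\beta)\in\Q\beta$.
Then $X$ and $Y$ are deformation equivalent.
Moreover, $\phi$ is a multiple of $e^\lambda g$, where $g$ is a parallel transport operator and $\lambda\in H^2(Y,\Z)$.
\end{proposition}

\begin{proof}
Here $S$ parametrizes all small twisted deformations of $\bY$.
Choose $s$ such that Lemma \ref{lem:finite} applies to $\bY_s$, and take $K_s$ from Proposition \ref{prop:deform}.
Each $(K_s)_x$ has finite support.
By \eqref{eq:BO}, it is simple and has no negative self-extensions.
So it is a shifted skyscraper sheaf of length one \cite[Lemma 4.5]{Huy}.

It follows, as in \cite[Corollaries 5.23 and 6.14]{Huy}, that $K_s$ is a shift of a twisted line bundle on the graph of a holomorphic map $g\colon X_s\to Y_s$.
By \eqref{eq:BO}, the map $g$ is injective, so it is an isomorphism.
Riemann--Roch for the graph shows that the cohomological transform of $K_s$ is $\pm e^\lambda g_*$.
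Here $\lambda$ is the first Chern class of the underlying smooth line bundle.
Since $\ch(K_s)=\ch(K)$, the claim follows.
\end{proof}

\section{Lagrangian kernels}\label{sec:lagrangian}

From now on, all hyperk\"ahler manifolds are of OG10 type unless stated otherwise.

\begin{reminder}\label{rem:LSV}
Laza--Sacc\`a--Voisin attach to a general cubic fourfold a projective manifold $J$ of OG10 type with a Lagrangian fibration $\pi\colon J\to\PP^5$ \cite{LSV}.
Put $f:=c_1(\pi^*\cO(1))$.
For a very general cubic, $\operatorname{NS}(J)=\Z f\oplus\Z h$ with $h^2=0$ and $(f,h)=1$, and the rational transcendental Hodge structure is the primitive cohomology of the cubic \cite[\S3]{Sac}.
Thus the period map of this family is dominant onto the twenty-dimensional quotient of $\Omega(\langle f,h\rangle^\perp)$.
For very general $J$, the only rational Hodge isometries of $\langle f,h\rangle^\perp$ are $\pm1$.

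By a theorem of Yu \cite{Yu}, the Poincar\'e bundle of the smooth fibers extends to a maximal Cohen--Macaulay sheaf $\mathcal{P}$ on $J\times_{\PP^5}J$, and $\Phi_{\mathcal{P}}$ is an autoequivalence of $D(J)$.
The theorem concerns compactified Prym varieties, and $J$ is a family of these after a smooth surjective base change.
Both properties can be tested after such a base change; for equivalences see \cite[Theorem 1.6]{GL}.
\end{reminder}

\begin{lemma}\label{lem:poincare}
For very general $J$, the isometry $\phi$ induced by $\Phi_{\mathcal{P}}$ preserves $\Ht(J,\Z)$ and its orientation.
It satisfies $\phi(\beta)=f$ and $\phi(f)=-\beta$.
\end{lemma}

\begin{proof}
The Fujiki relation gives $\int_Jf^5h^5=5!$.
Under the identification of Reminder \ref{rem:taelman}, the class of a point is therefore $\beta^5$, and the class of a fiber is $f^5$.
Up to shift, both $\Phi_{\mathcal{P}}$ and its inverse send a general point to a numerically trivial line bundle on a smooth fiber.
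Such a sheaf has Mukai vector $f^5$.
So $\phi(\beta)=f$ and $\phi(f)=\pm\beta$.
The functor commutes with tensoring by $\pi^*\cO(1)$, so $\phi$ commutes with $e_f$.
This forces $\phi(f)=-\beta$.

The isometry $\phi$ preserves the span of the unimodular sublattice $\langle\alpha,\beta,f,h\rangle$, and it acts by $\pm1$ on the complement.
It follows that
\[
\phi(\alpha)=-h+c\beta,\qquad\phi(h)=\alpha-cf
\]
for some $c\in\Q$.
For $c=0$ these formulas rotate the positive plane $\langle\alpha-\beta,h+f\rangle$.
By continuity in $c$, the orientation is preserved.

It remains to prove that $c\in\Z$.
Let $\mathcal{L}$ be the line bundle with class $h$.
The projection of its Mukai vector to the subalgebra generated by $H^2$ is the harmonic part of $(\alpha+h+2\beta)^5/5!$.
This is \cite[\S\S3--4]{Bec}, where the coefficient of $\beta$ for OG10 type is $(n+3)/4=2$.
We have
\[
\phi(\alpha+h+2\beta)=\alpha-h+(2-c)f+c\beta.
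\]
So $\Phi_{\mathcal{P}}(\mathcal{L})$ has rank one and first Chern class $-h+(2-c)f$.
This class is integral.
\end{proof}

\begin{definition}
Let $u,v$ be cusps whose primitive generators form a basis of a primitive isotropic sublattice.
Let $\bY$ and $\bX$ be projective models of $(v,\sigma)$ and $(u,\sigma)$.
A compatible equivalence from $\bY$ to $\bX$, with kernel $K$, is \textbf{Lagrangian} if the following hold:
\begin{enumerate}
\item there are Lagrangian fibrations $X\to\PP^5$ and $Y\to\PP^5$ whose hyperplane classes span the images of $v$ in $u^\perp/u$ and of $u$ in $v^\perp/v$
\item every $K_x$ and every $K_y$ is a Cohen--Macaulay sheaf of dimension five whose fundamental cycle has the class of a fiber.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:structure}
Let $K$ be a Lagrangian kernel.
Each $K_x$ and each $K_y$ is supported in a single fiber.
For a general fiber $F'\subseteq Y$, the restriction of $K$ to $F'\times X$ is a twisted line bundle on $F'\times F$, where $F\subseteq X$ is a general fiber.
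The line bundles $K_x$ on $F'$, for $x\in F$, are pairwise non-isomorphic.
\end{lemma}

\begin{proof}
Let $f$ be the hyperplane class on $X$, and let $\omega$ be ample.
Since $f^6=0$ and $f$ is nef, each component $Z$ of $\operatorname{Supp}K_y$ satisfies $\int_Zf\omega^4=0$.
So $Z$ lies in a fiber.
The support is connected because $K_y$ is simple.
The transposed kernel is also an equivalence, so the same applies to $K_x$, and the $K_x$ are pairwise non-isomorphic.

Fix a proper closed subset of $\PP^5$ containing the discriminant of $X$.
The points $y$ such that $K_y$ is supported over it form a closed subset of $Y$.
This subset is proper, because every $K_x$ is nonzero.
Take $y$ outside it, on a smooth fiber $F'$.
Then $K_y$ is Cohen--Macaulay of multiplicity one along a smooth fiber $F$, so it is a line bundle on $F$.
For $x\in F$, the support of $K_x$ contains $y$, and so it equals $F'$.
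Hence $K_{y'}$ is a line bundle on $F$ for every $y'\in F'$.
\end{proof}

\begin{proposition}\label{prop:lagrangian}
Let $u,v$ form a basis of a primitive isotropic sublattice $I\subseteq\Lambda$.
Let $W\subseteq\Lambda_\Q$ be a nondegenerate subspace of dimension four containing $I$.
For all $\sigma$ in a comeagre subset of $\Omega(W^\perp)$, there is a Lagrangian equivalence from a model of $(v,\sigma)$ to a model of $(u,\sigma)$.
\end{proposition}

\begin{proof}
Let $\mathcal{U}\subseteq\Omega(I^\perp)$ be the largest open set such that a Lagrangian equivalence exists at each of its projective points.
It is invariant under the stabilizer $\Gamma\subseteq G$ of the two cusps.

Let $J$ be very general.
Choose an oriented isometry $\iota\colon\Ht(J,\Z)\to\Lambda$ taking $\beta,f$ to $v,u$.
By Lemma \ref{lem:poincare}, the pairs $(J,\iota)$ and $(J,\iota\phi^{-1})$ are models for $v$ and $u$.
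The sheaf $\mathcal{P}$ is Cohen--Macaulay, with five-dimensional fibers over each smooth factor.
So it is flat over both factors, and it is a Lagrangian kernel.

Deform $\mathcal{P}$ by Proposition \ref{prop:deform}.
The fibrations deform along with the class $f$ \cite{Mat}.
For the restrictions to points of either factor, it is an open condition to have Tor-amplitude in $[-5,0]$ and support of dimension at most five.
By the acyclicity lemma, this condition says that they are Cohen--Macaulay sheaves of dimension five.
Their cycle classes are constant.
Hence the period of $(J,\iota)$ lies in $\mathcal{U}$.

Write $\Lambda=U^2\oplus T$ with $I\subseteq U^2$.
A point of $\Omega(I^\perp)$ has the form $\tau+au+bv$, with $\tau$ representing a point of $\Omega(T)$ and $a,b\in\C$.
Let $p\colon\Omega(I^\perp)\to\Omega(T)$ be the projection.
By Reminder \ref{rem:LSV}, the open set $p(\mathcal{U})$ is dense in one component of $\Omega(T)$.
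The two components are exchanged by an element of $\Gamma$: act by $-1$ on a copy of $U$ in $T$, and on a copy of $U$ in $U^2$ that contains $u$ and is orthogonal to $v$.
So $p(\mathcal{U})$ is dense.

The Eichler transvections attached to $u$ or $v$ and to $t\in T$ lie in $\Gamma$.
They translate $a$ or $b$ by $\pm(t,\tau)$.
If $P_\tau$ contains no nonzero rational vector, then these numbers are dense in $\C$, by Kronecker's theorem.
For such $\tau\in p(\mathcal{U})$, the whole fiber $p^{-1}(\tau)$ lies in $\mathcal{U}$.
Thus $\mathcal{U}$ contains the preimage of a comeagre set.
Finally, $p$ restricts to an isomorphism $\Omega(W^\perp)\to\Omega(T)$, and all points of $\Omega(W^\perp)$ are projective.
\end{proof}

\section{Locally free kernels}\label{sec:bundles}

\begin{definition}
Two cusps $v_1,v_2$ are \textbf{remote} if they are not orthogonal and their span contains no $x\in\Lambda$ with $-M\le x^2<0$.
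\end{definition}

Fix remote cusps $v_1,v_2$ and put $L:=\langle v_1,v_2\rangle^\perp$.
Let $\bY_1,\bY_2$ be models of $(v_1,\sigma)$ and $(v_2,\sigma)$.
A \textbf{common K\"ahler line} is a point that lies in both chambers under \eqref{eq:identify}.
It determines K\"ahler classes of equal square on $Y_1$ and $Y_2$.
Stability on $Y_1\times Y_2$ means slope stability with respect to their sum.

The next lemma composes two Lagrangian kernels, as in \cite{KK,HS}.
Stability is checked on the fibers of a Lagrangian fibration, as in \cite{OG}.

\begin{lemma}\label{lem:bundle}
For some projective $\sigma\in\Omega(L)$, there is a compatible equivalence from a model of $(v_1,\sigma)$ to a model of $(v_2,\sigma)$ whose kernel is a twisted vector bundle $\cE$.
Moreover, $\cE$ is stable for a nonempty open set of common K\"ahler lines.
\end{lemma}

\begin{proof}
Choose $U\subseteq\Lambda$ orthogonal to $v_1$ and $v_2$, and a cusp $u$ in $U_\Q$.
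Put $W:=U_\Q\oplus\langle v_1,v_2\rangle$.
By Proposition \ref{prop:lagrangian}, there is $\sigma$ with $N(\sigma)=W$ at which both pairs $(v_i,u)$ admit Lagrangian equivalences.
The rational N\'eron--Severi space of a model of $(u,\sigma)$ is $\langle v_1,v_2\rangle$.
By remoteness there are no walls.
By Lemma \ref{lem:models}, we may therefore assume that the two equivalences
\[
\Phi_i\colon D(\bY_i)\to D(\bX)
\]
have the same target.
Denote their kernels by $K^i$, and the corresponding fibrations of $X$ by $\pi_i$.
The sum of the two hyperplane classes is ample, since there are no walls.
So a fiber of $\pi_1$ meets a fiber of $\pi_2$ in a finite set.

Cohen--Macaulay sheaves that meet properly on a smooth variety are Tor-independent.
Hence $\Ext^*(K^2_{y_2},K^1_{y_1})$ is concentrated in degree five for all $y_1,y_2$.
Up to shift, these groups are the derived fibers of the kernel of $\Phi_2^{-1}\Phi_1$.
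That kernel is therefore a shift of a twisted vector bundle $\cE$.

Let $y_1$ be general, and put $V:=\cE_{y_1}$.
Then $K^1_{y_1}$ is a line bundle on a smooth fiber $Z$ of $\pi_1$, and $\pi_2|_Z$ is finite.
Let $F'\subseteq Y_2$ be a general fiber, and let $F$ be the fiber of $\pi_2$ given by Lemma \ref{lem:structure}.
Then $Z$ meets $F$ transversally, and
\[
V|_{F'}\cong\bigoplus_{x\in Z\cap F}(K^2_x)^{-1}.
\]
The summands have the same first Chern class and are pairwise non-isomorphic.

For a subsheaf $A\subseteq V$ with $0<\rk A<\rk V$, put
\[
\xi(A):=c_1(A)/\rk A-c_1(V)/\rk V.
\]
The degree of $\xi(A)$ on $F'$ is at most zero.
If it were zero, then the saturation of $A|_{F'}$ would be the sum of some of the displayed line bundles.
This would define a constructible subset of $Z$ with exactly $\rk A$ points in a general fiber of $\pi_2|_Z$.
That is impossible, because $Z$ is irreducible.
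So the degree is negative.
By the Fujiki relation, this means that
\[
(\xi(A),f)\le-(\rk V)^{-2},
\]
where $f$ is the hyperplane class of $Y_2$.
On the other hand, $(\xi(A),\omega)$ is bounded above, uniformly in $A$ and in $\omega$ ranging over a compact set of K\"ahler classes.
Degrees with respect to a K\"ahler class are positive multiples of Beauville--Bogomolov pairings.
Hence $V$ is stable for $f+\epsilon\omega$ whenever $\epsilon>0$ is small, uniformly in such $\omega$.
The same argument applies to $\cE_{y_2}$ for general $y_2$.

Under \eqref{eq:identify}, both $Y_i$ have rational N\'eron--Severi space $U_\Q$, and both hyperplane classes span $u$.
So the positive lines of $U_\R$ close to $u$ are ample on both manifolds.
Take $\omega$ in a small ball of common K\"ahler classes.
For the resulting open set of lines $[f+\epsilon\omega]$, the general restrictions of $\cE$ in both directions are stable.
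The degree of a class on $Y_1\times Y_2$ is a positive combination of its degrees on the two factors.
So $\cE$ is stable.
\end{proof}

The following is Markman's twistor argument \cite[\S5]{Mar24}, with the observation of \cite{KK}.

\begin{proposition}\label{prop:twistor}
Let $v_1,v_2$ be remote cusps orthogonal to a projective period $\sigma$.
If models $\bY_1$ of $(v_1,\sigma)$ and $\bY_2$ of $(v_2,\sigma)$ have a common K\"ahler line, then $\bY_1\sim\bY_2$.
\end{proposition}

\begin{proof}
By a \emph{triple} over a point of $\Omega(L)$ we mean two models for $v_1$ and $v_2$ with that period, together with a compatible twisted vector bundle $\cE$ satisfying \eqref{eq:BO}.
The period need not be projective.
Define $B_i\in H^2(Y_i,\Q)$ by requiring that $\iota_i(e^{B_i}\alpha)$ span the other cusp.
Then $\iota_ie^{B_i}$ identifies $H^2(Y_i,\Q)$ with $L$, and the twist of $\bY_i$ is $B_i^{0,2}$.
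By Lemma \ref{lem:hodge}, the class $e^{B_1-B_2}\ch(\cE)$ stays of type $(p,p)$ under all deformations along $\Omega(L)$.
In particular its component of degree two vanishes, so $c_1(\cE)/\rk\cE=B_2-B_1$.

Suppose that $\cE$ is stable for a common K\"ahler line $\omega$ over $\sigma'$.
We claim that the triple extends to every point of the conic $\Omega(P_{\sigma'}\oplus\omega)$, with the orthogonal line inside $P_{\sigma'}\oplus\omega$ as a common K\"ahler line.
Rotate the two hyperk\"ahler structures together.
The class $c_2(\mathcal{E}nd\,\cE)$ is of type $(2,2)$ on every fiber.
By Verbitsky's theorem, $\cE$ therefore has a unitary connection whose trace-free curvature is of type $(1,1)$ on every fiber \cite{Ver96}; see \cite[Proposition 5.15]{Mar24} for its use with twisted bundles.
We may normalize the central curvature to be the harmonic form representing $-2\pi i(B_2-B_1)$.
This connection defines a compatible twisted bundle on each fiber.
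The untwisted bundles $\mathcal{H}om(\cE_y,\cE_{y'})$ on $Y_2$ are hyperholomorphic, so their cohomology has constant dimension along the conic \cite[Corollary 8.1]{Ver96}.
Hence \eqref{eq:BO} persists, and the claim follows.

Call a point of $\Omega(L)$ \emph{generic} if it is orthogonal to no nonzero rational vector of $L$.
At a generic point of the conic, $\cE$ is polystable and simple, so it is stable.
Both N\'eron--Severi groups vanish there.
Hence $\cE$ has no nonzero subsheaf of smaller rank, and every positive line is a common K\"ahler line.
We may thus continue along any twistor conic through that point.

Start with the triple of Lemma \ref{lem:bundle} and a very general line in the open set provided there.
Its conic contains generic points.
Any two generic points are joined by a chain of twistor conics that meet in generic points \cite[Lemma 5.8]{Mar24}.
So there is a triple with stable bundle over every generic point.

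Finally, let $\omega$ be a very general common K\"ahler line of the given models.
The conic $\Omega(P_\sigma\oplus\omega)$ contains a generic point.
Moving along it, we get a triple over $\sigma$ for which $\omega$ is a common K\"ahler line.
Its bundle gives an equivalence by \eqref{eq:BO}.
Its models have the same chambers as $\bY_1$ and $\bY_2$, so we conclude by Lemma \ref{lem:models}(3).
\end{proof}

\section{Connecting the models}\label{sec:connect}

The next lemma supplies enough remote pairs, even for Picard number one.

\begin{lemma}\label{lem:binary}
Let $v_1,v_2$ be non-orthogonal cusps.
Let $y\in\Lambda_\Q$ be orthogonal to both, with $y^2>0$.
There is $\gamma\in G$, acting trivially on $\langle v_1,y,v_2\rangle^\perp$, with the following properties:
\begin{enumerate}
\item the cusp $w:=\gamma v_1$ is remote from $v_1$ and from $v_2$
\item the map $v_1^\perp/v_1\to w^\perp/w$ of \eqref{eq:identify}, followed by $\gamma^{-1}$, is the reflection $R_y$ in $y$.
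\end{enumerate}
\end{lemma}

\begin{proof}
Choose rational generators with $y^2=-2(v_1,v_2)$.
Identify $\langle v_1,y,v_2\rangle$ with the space of binary quadratic forms by
\[
v_1=e_1^2,\qquad y=2e_1e_2,\qquad v_2=e_2^2.
\]
Then $\operatorname{SL}_2$ acts by isometries, and we let it act trivially on the orthogonal complement.
Consider the unipotent element
\[
\gamma\colon\quad e_1\mapsto(1+m)e_1+me_2,\qquad e_2\mapsto-me_1+(1-m)e_2.
\]
It lies in $G$ for every sufficiently divisible integer $m>0$.
Put $a:=m+1$ and $b:=m$, so that $w=a^2v_1+aby+b^2v_2$.

Choose $d>0$ such that $dx\in\Z v_1+\Z y+\Z v_2$ for all $x\in\Lambda\cap\langle v_1,y,v_2\rangle$.
Let $x\in\Lambda\cap\langle v_1,w\rangle$.
Since $a$ and $b$ are coprime, we have $dx=jv_1+k(ay+bv_2)$ with $j,k\in\Z$.
Therefore
\[
d^2x^2=-y^2\,kl,\qquad\text{where } l:=jb-ka^2.
\]
Suppose that $-M\le x^2<0$.
After changing the sign of $x$, both $k$ and $l$ lie between $1$ and $C:=d^2M/y^2$.
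But $a^2\equiv1\pmod b$, so $b$ divides $k+l$.
This is impossible for $m>2C$.
The plane $\langle v_2,w\rangle$ is treated in the same way, using $b^2\equiv1\pmod a$.
This proves (1).

The lift of $y$ to $\langle v_1,w\rangle^\perp$ is $y+\frac{2a}{b}v_1=\frac2b\,e_1(ae_1+be_2)$.
Its image under $\gamma^{-1}$ is
\[
\tfrac2b\bigl((1-m)e_1-me_2\bigr)e_1\equiv-y\pmod{v_1}.
\]
Vectors orthogonal to $v_1,y,v_2$ are unchanged.
This proves (2).
\end{proof}

\begin{theorem}\label{thm:connect}
Any two models with the same projective period are compatibly equivalent.
\end{theorem}

\begin{proof}
Let $\sigma$ be the period, and put $N:=N(\sigma)$.

First, suppose that the models have the same cusp $v_1$.
Here we follow the wall-crossing idea of \cite{MSYZ}.
By Lemma \ref{lem:models}, we may assume that their chambers share a facet on a wall $\delta^\perp$.
Choose a cusp $v_2\subseteq N$ that is not orthogonal to $v_1$.
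Regard $\delta$ as a vector of $N':=N\cap\langle v_1,v_2\rangle^\perp$.
This space has one positive direction, so $\delta$ is orthogonal to a positive vector of $N'$.
Choose $y\in N'$ very close to that vector, with $(y,\delta)\ne0$.
Then the line spanned by $R_y\delta$ is close to $\Q\delta$ and different from it.
By Lemma \ref{lem:models}(1), the lines spanned by elements of $\Delta(v_1)$ are discrete among negative lines.
So $R_y\delta$ is not proportional to an element of $\Delta(v_1)$.

Take $w\subseteq N$ from Lemma \ref{lem:binary}.
By part (2) of that lemma, the hyperplane $\delta^\perp$ is not a wall of $\mathbb{H}(w,\sigma)$.
A general point of the common facet therefore lies inside a chamber for $w$.
This chamber meets both of the given ones.
Two applications of Proposition \ref{prop:twistor} give the equivalence.

Next, suppose that the cusps $v_1,v_2$ of the two models are not orthogonal.
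Choose a positive $y\in N\cap\langle v_1,v_2\rangle^\perp$, and take $w\subseteq N$ from Lemma \ref{lem:binary}.
The union of the chambers is dense for each cusp.
So Proposition \ref{prop:twistor} shows that a model of $(w,\sigma)$ is equivalent to some model of $(v_1,\sigma)$ and to some model of $(v_2,\sigma)$.
Now apply the first case.

Finally, suppose that the cusps are distinct and orthogonal.
The rational points of the smooth quadric of isotropic lines in $N$ are Zariski dense.
So some cusp in $N$ is orthogonal to neither, and we apply the second case twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isometries}]
Choose an oriented isometry $\iota\colon\Ht(X,\Z)\to\Lambda$.
It makes $\bX$ a model with some projective period $\sigma$.

Assume (2), and rescale $\phi$ to be the integral isometry.
Then $(\bY,\iota\phi^{-1})$ is a model with period $\sigma$.
So (1) follows from Theorem \ref{thm:connect}.

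Assume (1).
By Lemma \ref{lem:hodge}, the cusp $v:=\Q\,\iota\phi^{-1}(\beta)$ is orthogonal to $\sigma$.
Let $(\mathbf{Z},\iota')$ be a model of $(v,\sigma)$.
Theorem \ref{thm:connect} gives an equivalence $D(\mathbf{Z})\to D(\bX)$ inducing $\iota^{-1}\iota'$.
Its composite with the given equivalence induces $\phi\iota^{-1}\iota'$, which takes $\beta$ into $\Q\beta$.
By Proposition \ref{prop:cusp}, the manifold $Y$ is deformation equivalent to $Z$, and $\phi\iota^{-1}\iota'$ is a multiple of some $e^\lambda g$.
Both $e^\lambda g$ and $\iota^{-1}\iota'$ are orientation-preserving integral isometries.
This proves (2).
\end{proof}

\section{Ramifications}\label{sec:ramifications}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Assume (1).
The equivalence has a kernel \cite{Orl}, the variety $Y$ is hyperk\"ahler \cite[Theorem 0.4]{HN}, and a similitude is induced by Reminder \ref{rem:taelman}.
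So (2) follows from Theorem \ref{thm:isometries}.

Assume (2).
The Hodge isometry that fixes $\alpha,\beta$ and acts by $-1$ on $H^2$ reverses the orientation.
Hence there is an orientation-preserving Hodge isometry, and Theorem \ref{thm:isometries} gives (1).

The lattice $T^\sharp(X)$ is the orthogonal complement of the algebraic classes in $\Ht(X,\Z)^\vee$.
So (2) implies (3).

Conversely, let $g\colon T^\sharp(X)\to T^\sharp(Y)$ be a Hodge isometry.
A vector of $\Ht(X,\Z)^\vee$ lies in $\Ht(X,\Z)$ exactly when its square is an integer.
So $g$ identifies the usual transcendental lattices $T(X)$ and $T(Y)$.
Glue $\Ht(X,\Z)$ to the positive definite lattice $A_2$ along their discriminant groups.
The result is an even unimodular lattice $\widehat\Lambda_X$ of signature $(6,22)$.
The saturation of $T(X)\oplus A_2$ in $\widehat\Lambda_X$ consists of the pairs in $T^\sharp(X)\oplus A_2^\vee$ whose classes in $\Z/3$ match.
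For one choice of sign, $g\oplus(\pm1)$ identifies this saturation with the corresponding one in $\widehat\Lambda_Y$.
Its orthogonal complement is $U\oplus\operatorname{NS}(X)$.
Since this contains $U$, the isometry extends to $\widehat\Lambda_X\to\widehat\Lambda_Y$ \cite[Theorem 1.14.4]{Nik}.
Restricting to the orthogonal complement of $A_2$ gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
Two proportional isometries agree up to sign, and the shift functor acts by $-1$.
The claim follows from Theorem \ref{thm:isometries}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Denote the set in question by $\Sigma$.
If $\Sigma$ is nonempty, then all fibers of $Y_2$ are of OG10 type by Theorem \ref{thm:torelli}.
The lattices $\Hom(\Ht(Y_{1,s},\Z),\Ht(Y_{2,s},\Z))$ then form a polarizable variation of Hodge structure.
The set $\Sigma$ is the image in $S$ of those components of its locus of Hodge classes that consist of isometries.
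There are countably many components, and each has Zariski closed image \cite{CDK}.
This proves the first claim.

If $\operatorname{FM}(K)$ is nonempty, then it is a dense open set by \cite[Theorem 1.2]{GL}.
If the geometric generic fibers are partners, spread out a kernel over a variety dominating $S$ and apply the same theorem there.
In both cases $\Sigma$ contains a dense open set.
Such a set is not covered by countably many proper closed subsets.
So $\Sigma=S(\C)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli}]
Let $w^\perp$ be the complement of $w$ in the Mukai lattice of $S$.
There is a primitive Hodge isometric embedding $w^\perp\subseteq H^2(X,\Z)$, whose orthogonal complement is spanned by the exceptional divisor \cite{PR13,PR14}.
So $T(X)=T(S)$.
Let $t\in T^\sharp(X)$.
Then $3t\in T(X)$.
Moreover, $t$ lies in the dual of $w^\perp$, a lattice of discriminant $2$, so $2t\in T(X)$.
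Hence $T^\sharp(X)=T(S)$, and likewise $T^\sharp(X')=T(S')$.
Now combine Theorem \ref{thm:torelli} with the derived Torelli theorem for K3 surfaces \cite{Orl}.
\end{proof}

\end{document}
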